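\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}
\newtheorem{assum}[theo]{Assumption}
\newtheorem{defn}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Scc}{Scc}
\DeclareMathOperator{\Var}{Var}
\newcommand{\C}{\mathcal{C}}

\begin{document}

\title{On the giant strongly connected component of\\ percolated vertex-transitive digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the random digraph obtained by keeping each arc of a finite vertex-transitive digraph independently with probability $p$. We prove that if the degree is sublinear in the number of vertices, then the supercritical giant strongly connected component is unique, and almost every pair of vertices joined by a directed path is joined through it. This settles the directed form of Benjamini's uniqueness conjecture, whose undirected form is a theorem of Easo and Hutchcroft. For linear degrees we determine exactly when uniqueness fails. Outside these exceptions, we also show that giant out-components, giant in-components and the giant strongly connected component all appear at the same sharp threshold.
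\end{abstract}

\section{Introduction}

Large directed networks often have the shape of a \emph{bow-tie}. There is one giant strongly connected component, a set of vertices leading into it, and a set of vertices that it leads to, and these account for nearly all the connected pairs. The term comes from measurements of the World Wide Web \cite{Broder}. The phenomenon was first proved for the directed Erd\H os--R\'enyi graph \cite{Karp,Luczak}, and giant strongly connected components have since been analyzed for prescribed degrees \cite{CF}, for finitely many vertex types \cite{BGJ}, and for bidirected expanders \cite{ABS}. In all of these models, randomness or expansion of the underlying graph makes it easy to connect two large sets of vertices. For general locally convergent digraphs, a connectivity condition of this kind has to be assumed \cite{HP}.

This paper asks whether symmetry alone forces a bow-tie. For undirected graphs, Benjamini \cite{Benjamini} conjectured in 2001 that supercritical percolation on a finite vertex-transitive graph of bounded degree has only one giant component. A related conjecture appears in \cite{AlonBS}. Easo and Hutchcroft \cite{EH} proved Benjamini's conjecture for all degrees, apart from an explicit family of dense exceptions. Easo \cite{Easo} then characterized the sequences of such graphs that have a percolation threshold. To our knowledge, both questions have remained open for vertex-transitive digraphs, even of bounded degree. We answer them here, with no assumption of expansion, reversibility or local convergence.

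The directed problem has two additional difficulties. First, a giant undirected component is seen by a positive fraction of the vertices, whereas a giant out-component may belong to one exceptional vertex. We show that such a vertex cannot appear before the threshold for typical vertices. Second, when the degree is large one must exclude that a bounded set of arcs changes the macroscopic picture. In a digraph, one arc can raise the number of connected pairs from linear to quadratic in the number of vertices, for instance by joining the center of an in-star to that of an out-star. We deal with this by hiding the given arcs inside a long random walk that cannot be detected in the percolation configuration, and then removing the walk with a recurrence argument. The rest of the proof adapts ideas from \cite{EH,Easo,Vanneuville}, which are credited where they are used.

Section~\ref{S.Model} describes the model and Section~\ref{S.Main} states the three main theorems. Their proofs occupy Section~\ref{S.Proofs}.

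\section{The Model}\label{S.Model}

All digraphs are finite and have no loops or parallel arcs. Two opposite arcs are allowed. Let $G=(V,E)$ be a connected digraph on $n$ vertices whose automorphism group $\Gamma$ acts transitively on $V$, and fix a vertex $o$. All in-degrees and out-degrees have a common value $d$, so $G$ is strongly connected. We study sequences $G_n$ of such digraphs, with $n$ tending to infinity along an arbitrary set of integers, and usually omit the subscript.

Under $P_p$, each arc is \emph{open} with probability $p$, independently of the others, and $\omega$ denotes the set of open arcs. We write $x\to y$ if there is an open directed path, possibly of length zero, from $x$ to $y$. The out-component, in-component and strongly connected component of $x$ are
$$\Out(x)=\{y:x\to y\},\qquad \In(x)=\{y:y\to x\},\qquad \Scc(x)=\Out(x)\cap\In(x).$$
For $U\subseteq V$, the sets $\Out(U)$ and $\In(U)$ are the corresponding unions. Let $\C_1$ and $\C_2$ be the largest and second largest strongly connected components, with ties broken arbitrarily, and put
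$$L=\max_{x\in V}\max\{|\Out(x)|,|\In(x)|\}.$$

\begin{example}\label{E.Models}
The following models are of this form.
\begin{enumerate}
\item[a)] \emph{Directed Erd\H os--R\'enyi graph:} $G$ is the complete digraph.
\item[b)] \emph{Oriented percolation on a torus:} $V=(\mathbb Z/N\mathbb Z)^k$, with arcs $(x,x+e_i)$ for $1\le i\le k$. Either of $N$ and $k$ may grow.
\item[c)] \emph{Cayley digraphs:} $V$ is a finite group, with arcs $(g,gs)$ for $s$ in a generating set that need not be closed under inversion.
\item[d)] \emph{Bidirected graphs:} each edge of an undirected vertex-transitive graph is replaced by two opposite arcs. Percolation on bidirected graphs is studied in \cite{ABS} for expanders and in \cite{LRS} for infinite transitive graphs. Both papers rely on a coupling with undirected percolation, which is not available for a general digraph.
\end{enumerate}
\end{example}

\section{Main Results}\label{S.Main}

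We use directed versions of two definitions from \cite{EH}. Our definition of supercriticality asks only that \emph{some} vertex have a giant out-component or in-component.

\begin{defn}
A sequence $p_n\in[0,1]$ is \emph{supercritical} if, for some $\epsilon>0$,
$$\liminf_{n\to\infty}P_{(1-\epsilon)p_n}(L\ge\epsilon n)>0.$$
\end{defn}

\begin{defn}
A sequence $G_n$ is \emph{molecular} if there is a constant $K$ such that, for every $n$, we have $d\ge n/K$ and $G_n$ can be disconnected by deleting a $\Gamma$-invariant set of at most $Kn$ arcs.
\end{defn}

Two complete digraphs of the same size joined by a bidirected perfect matching give a molecular sequence.

\begin{assum}\label{A}
The sequence $G_n$ has no molecular subsequence.
\end{assum}

This assumption is satisfied whenever $d=o(n)$.

\subsection{Connection probabilities}

The first theorem says that a giant out-component at a single vertex connects every pair of vertices with positive probability, once $p$ is slightly increased. It does not need Assumption~\ref{A}. Its undirected counterpart is Theorem~2.1 in \cite{EH}, which extends an argument of Schramm for bounded degrees.

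\begin{theo}\label{T.TwoPoint}
For all $\alpha,\epsilon\in(0,1)$ there are $\delta>0$ and $n_0$ with the following property. If $G$ is a connected vertex-transitive digraph on $n\ge n_0$ vertices, $p\le 1$, and $P_{(1-\epsilon)p}(L\ge\alpha n)\ge\alpha$, then
$$pd\ge1+\epsilon/8\qquad\text{and}\qquad P_p(x\to y)\ge\delta\quad\text{for all }x,y\in V.$$
\end{theo}

\subsection{Uniqueness and the bow-tie structure}

Call an ordered pair $(x,y)$ \emph{stray} if $x\to y$ but $(x,y)\notin\In(\C_1)\times\Out(\C_1)$. Let $Z_n$ be the number of stray pairs. Below, $\xrightarrow{P}$ denotes convergence in probability under $P_{p_n}$.

\begin{theo}\label{T.Unique}
For a sequence of connected vertex-transitive digraphs, the following are equivalent.
\begin{enumerate}
\item[a)] Assumption~\ref{A} holds.
\item[b)] Along every subsequence, and for every supercritical $p_n$ on it, $Z_n/n^2\xrightarrow{P}0$.
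\item[c)] Along every subsequence, and for every supercritical $p_n$ on it, $|\C_2|/n\xrightarrow{P}0$.
\end{enumerate}
\end{theo}

Statement (b) is the bow-tie structure. Apart from $o(n)$ exceptions, a vertex that does not reach $\C_1$ has an out-component of size $o(n)$, and a vertex that does reach $\C_1$ has an out-component that differs from $\Out(\C_1)$ by $o(n)$ vertices. The same holds for in-components.

\begin{remark}
Theorem~\ref{T.Unique} contains the uniqueness theorem of \cite{EH}. In Example~\ref{E.Models}(d), explore $\Out(x)$ and then $\Out(x')\setminus\Out(x)$. These two sets have the same joint law as $K_x$ and $K_{x'}\setminus K_x$, where $K_x$ is the undirected percolation cluster of $x$ (see, e.g., \cite{LRS}). For independent uniform vertices $x,x'$, statement (b) shows that with high probability they are not both of linear size.
\end{remark}

\subsection{Phase transition}

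On the complete digraph, giant out-components, in-components and strongly connected components all appear at $p=1/n$. At $p=(1+\epsilon)/n$ the strongly connected giant contains a fraction of the vertices that is asymptotic to $4\epsilon^2$ as $\epsilon\downarrow0$ \cite{Karp,Luczak}. The thresholds also coincide on the bidirected expanders of \cite{ABS}. On infinite transitive graphs they can differ, as they do on a bidirected regular tree \cite{LRS}. Our last theorem shows that on finite transitive digraphs they agree, and that the quadratic lower bound is universal.

\begin{theo}\label{T.Phase}
Under Assumption~\ref{A} there is a sequence $p_c=p_c(G_n)\in(0,1]$ such that the following hold for every $\epsilon\in(0,1)$.
\begin{enumerate}
\item[a)] If $p_n\le(1-\epsilon)p_c$, then $L/n\xrightarrow{P}0$.
\item[b)] If $p_c/(1-\epsilon)\le p_n\le1$, then $P_{p_n}\big(|\C_1|\ge(\epsilon^2-\eta)n\big)\to1$ for every $\eta>0$.
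\end{enumerate}
In particular, $p_n$ is supercritical if and only if $\liminf p_n/p_c>1$.
\end{theo}

\begin{remark}
We make no claim about the critical regime $p_n\sim p_c$, and we do not identify the limit of $|\C_1|/n$. It can happen that $p_c\to1$, as on a directed cycle, and then the supercritical phase is empty.
\end{remark}

\section{Proofs}\label{S.Proofs}

We prove the theorems in the order in which they were stated. Write
$$\chi(p)=E_p|\Out(o)|,\qquad R(\omega)=\frac{|\{(x,y):x\to y\}|}{n^2},\qquad X(\omega)=\frac{|\C_1|}{n}.$$
By transitivity $\chi(p)=nE_pR=E_p|\In(o)|$, so reversing all the arcs leaves $\chi$ unchanged. For $q\le p$, we write $\omega_q\subseteq\omega_p$ for the usual monotone coupling. We use Harris' inequality throughout: under a product measure, two increasing events are positively correlated, and so are two decreasing events. We also use that a random variable $Y\in[0,1]$ with mean at least $c$ satisfies $P(Y\ge c/2)\ge c/2$.

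\subsection{Connection probabilities}

The first lemma is a directed version, for an arbitrary initial set, of Vanneuville's stochastic comparison \cite{Vanneuville}. For $h>0$ let
$$m_h(p)=1-E_p\big[e^{-h|\Out(o)|}\big].$$

\begin{lemma}\label{L.Compare}
If $m_h(p)\le\epsilon<1$, then
\begin{equation}\label{eq:chi}
\chi((1-\epsilon)p)\le\frac1{h(1-\epsilon)},
\end{equation}
and for all $U\subseteq V$ and $s>0$,
\begin{equation}\label{eq:tail}
P_{(1-\epsilon)p}(|\Out(U)|\ge s)\le\exp\big\{-h\big(s-E_p|\Out(U)|\big)\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Color each vertex green with probability $1-e^{-h}$, independently of everything else. Let $\mathcal N$ be the event that $\Out(U)$ contains no green vertex. We explore $\Out(U)$ without looking at the colors. Start with $D=U$. At each step reveal a new arc $e=(u,v)$ with $u\in D$ and $v\notin D$, and add $v$ to $D$ if $e$ is open.

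Condition on the history before $e$ is revealed. Let $\mathcal N_0$ and $\mathcal N_1$ be the events that no green vertex can be reached from $D$ and from $v$, respectively, along unrevealed open arcs other than $e$. Both events are decreasing, $P(\mathcal N_1)\ge1-m_h(p)$, and
$$\mathcal N=\mathcal N_0\cap(\{e\text{ closed}\}\cup\mathcal N_1).$$
By Harris' inequality,
$$P(e\text{ open}\mid\mathcal N)\ge\frac{p\,P(\mathcal N_0\cap\mathcal N_1)}{P(\mathcal N_0)}\ge(1-\epsilon)p.$$
Hence the exploration conditioned on $\mathcal N$ can be generated from the uniform variables that define $\omega_{(1-\epsilon)p}$, in such a way that every arc it finds closed is closed in $\omega_{(1-\epsilon)p}$. When it stops, all the arcs leaving $D$ have been found closed, so $D$ contains the out-component of $U$ in $\omega_{(1-\epsilon)p}$. Thus, for every increasing $\varphi\ge0$,
$$E_{(1-\epsilon)p}\,\varphi(|\Out(U)|)\le\frac{E_p\big[\varphi(|\Out(U)|)\,e^{-h|\Out(U)|}\big]}{E_p\big[e^{-h|\Out(U)|}\big]}.$$
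For \eqref{eq:chi}, take $U=\{o\}$ and $\varphi(t)=t$, and use $te^{-ht}\le1/h$. For \eqref{eq:tail}, take $\varphi(t)=1(t\ge s)$ and apply Jensen's inequality to the denominator.
\end{proof}

The next lemma passes from an exceptional vertex to a typical one.

\begin{lemma}\label{L.Hub}
For all $\alpha,\epsilon\in(0,1)$ there is $c>0$ such that $P_{(1-\epsilon)^2p}(L\ge\alpha n)\ge\alpha$ implies $\chi(p)\ge cn$.
\end{lemma}

\begin{proof}
Put $q=(1-\epsilon)p$. Reversing the arcs if necessary, we may assume that under $P_{(1-\epsilon)q}$ some vertex has an out-component of size at least $\alpha n$ with probability at least $\alpha/2$.

Choose $h$ with $m_h(q)=\epsilon$, and choose $K=K(\alpha,\epsilon)$ such that $te^{-\alpha t/2}<\alpha\epsilon/4$ for all $t>K$. We have $\epsilon=m_h(q)\le h\chi(q)$, so $\chi(p)\ge\epsilon n/K$ if $hn\le K$. Assume then that $hn>K$. Since $1-e^{-t}\le\min\{1,t\}$,
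\begin{equation}\label{eq:medium}
P_q\big(|\Out(o)|\ge\epsilon/(2h)\big)\ge\epsilon/2.
\end{equation}

Let $U$ be any set with $|U|\ge\epsilon/(2h)$. When there are vertices with out-components of size at least $\alpha n$, select one of them uniformly at random. By transitivity the selected vertex is uniform on $V$, so
$$P_{(1-\epsilon)q}(|\Out(U)|\ge\alpha n)\ge\frac{\alpha|U|}{2n}\ge\frac{\alpha\epsilon}{4hn}>e^{-\alpha hn/2}.$$
Comparing with \eqref{eq:tail} gives
\begin{equation}\label{eq:sets}
E_q|\Out(U)|\ge\alpha n/2.
\end{equation}

Now condition on the out-component of $o$ in $\omega_q$ being $U$. This does not affect the arcs whose tails are outside $U$. The arcs from $U$ to $V\setminus U$ belong to $\omega_p$ independently, with probability $(p-q)/(1-q)\ge\epsilon q$. In any configuration, each vertex of $\Out(U)\setminus U$ is reached by an open path having exactly one arc with tail in $U$. It therefore remains reachable with probability at least $\epsilon$ if each open arc leaving $U$ is retained with probability $\epsilon$. So the conditional expected size of the out-component of $o$ in $\omega_p$ is at least $\epsilon E_q|\Out(U)|$. Together with \eqref{eq:medium} and \eqref{eq:sets}, this gives $\chi(p)\ge\alpha\epsilon^2n/4$.
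\end{proof}

We also need a standard bound on the diameter (see \cite{Soares}).

\begin{lemma}\label{L.Diameter}
In a connected digraph with at most $n$ vertices and all in-degrees and out-degrees equal to $r\ge1$, each vertex is joined to every other by a directed path of length at most $3n/r$.
\end{lemma}

\begin{proof}
Every set of vertices has as many entering arcs as leaving arcs, so the digraph is strongly connected. Let $V_j$ be the set of vertices at distance $j$ from a given vertex, and suppose $V_{j+1}\neq\varnothing$. At most $|V_j||V_{j+1}|$ arcs leave $V_0\cup\dots\cup V_j$, so at most that many enter it. Counting the arcs with tail in $V_{j+1}$ gives $r\le|V_j|+|V_{j+1}|+|V_{j+2}|$. Now sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.TwoPoint}]
All constants in this proof depend only on $\alpha$ and $\epsilon$. Let $q=(1-\epsilon/4)p$. Since $(1-\epsilon/4)^2q\ge(1-\epsilon)p$, Lemma~\ref{L.Hub} gives $\chi(q)\ge cn$. Counting paths shows that $\chi(q)\le1/(1-qd)$ when $qd<1$. Hence $qd\ge1-1/(cn)$, and $pd\ge1+\epsilon/8$ for large $n$. In particular, $p\ge1/n$.

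The pairs $(u,v)$ with $u\ne v$ and $P_q(u\to v)\ge c/2$ form a $\Gamma$-invariant digraph, whose degree is at least $cn/4$ for large $n$. Its components, which we call blocks, are permuted by $\Gamma$, and there are $m\le4/c$ of them. By Lemma~\ref{L.Diameter} and Harris' inequality, $P_q(u\to v)\ge\delta_1>0$ whenever $u$ and $v$ lie in the same block.

Suppose that $G$ has an arc from a block $A$ to another block $B$. The orbit of this arc contains at least $n$ arcs, divided equally among at most $m^2$ ordered pairs of blocks. So at least $n/m^2$ arcs go from $A$ to $B$. Fix $x\in A$ and $y\in B$. Each of these arcs $(u,v)$ satisfies $x\to u$ and $v\to y$ in $\omega_q$ with probability at least $\delta_1^2$. Hence, with probability at least $\delta_1^2/2$, at least $\delta_1^2n/(2m^2)$ of them do. Given $\omega_q$, they belong to $\omega_p$ independently, each with probability at least $p-q\ge\epsilon/(4n)$. It follows that $P_p(x\to y)\ge\delta_2>0$.

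Since $G$ is strongly connected, any two blocks are joined by at most $m$ such steps. Harris' inequality finishes the proof.
\end{proof}

\subsection{Uniqueness and the bow-tie structure}

There are three parts. We first show that adding boundedly many arcs does not change $R$ asymptotically. This implies that $X$ is concentrated at suitable values of the parameter, and concentration in turn implies Theorem~\ref{T.Unique}.

\subsubsection{Adding a bounded number of arcs}\label{SS.Bounded}

The goal of this part is the following result.

\begin{prop}\label{P.Bounded}
Suppose that Assumption~\ref{A} holds, $d\to\infty$ and $\liminf pd>1$. If $F=F_n\subseteq E$ has bounded size, then $E_p[R(\omega\cup F)-R(\omega)]\to0$.
\end{prop}

When $p$ is small, $\omega$ may contain no image of $F$ under $\Gamma$, so $\omega\cup F$ cannot be compared directly with $\omega$. The corresponding step in \cite{EH} attaches large undirected clusters to the endpoints of the edges and then sprinkles. We instead separate the arcs of $F$ by long stretches of random walk.

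The walks are of the form $\gamma_t=\gamma_{t-1}s_t$ on $\Gamma$, where $\gamma_0$ is uniform and $\gamma_0,s_1,s_2,\dots$ are independent. The position at time $t$ is the vertex $z_t=\gamma_to$. A $\Gamma$-invariant set of arcs $S=S_n\subseteq E$ is called \emph{heavy} if $p|S|\to\infty$. We allow three kinds of steps.
\begin{itemize}
\item In a \emph{free step}, $s_t$ is uniform on $\{s:(o,so)\in E\}$.
\item In an \emph{arc step} associated with a heavy set $S$, either $s_t$ is uniform on $\{s:(o,so)\in S\}$, or $s_t$ is deterministic and $S$ is the orbit of $(o,s_to)$.
\item In a \emph{jump}, $s_t$ is an arbitrary deterministic element of $\Gamma$.
\end{itemize}
Arc steps and jumps are called \emph{special}. A free step moves to a uniform out-neighbor. After it, $\gamma_t$ is uniform on $\{\gamma:\gamma o=z_t\}$ given $z_0,\dots,z_t$. Consequently, an arc step that follows a free step traverses a uniform arc of $S$ out of the current vertex.

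\begin{lemma}\label{L.Plant}
Suppose that $d\to\infty$ and $\liminf pd>1$, and let $\ell=\lceil d^{1/10}\rceil$. Fix positive integers $k,j_1,\dots,j_k$. Consider a walk, independent of $\omega$, that makes $j_i\ell$ free steps followed by one special step, for $i=1,\dots,k$ in turn. Let $H$ be the set of arcs traversed by its free steps and arc steps. Then the total variation distance between the laws of $\omega\cup H$ and $\omega$ tends to zero.
\end{lemma}

\begin{proof}
Let $T=O(\ell)$ be the number of steps and put $\lambda=pd$. Constants $C$ do not depend on $n$. Say that $H$ is \emph{good} if it is a union of vertex-disjoint directed paths and, for each heavy set $S$ used by an arc step,
\begin{equation}\label{eq:good}
|H\cap S|\le k+m_Sd^{-1/2},\qquad\text{where }m_S=|S|/n.
\end{equation}
At least one of any two consecutive steps is free. So, given $\gamma_0,\dots,\gamma_{t-2}$, the position $z_t$ takes any particular value with probability at most $1/d$. With probability $1-O(T^2/d)$ we thus have $z_t\notin\{z_0,\dots,z_{t-2}\}$ for all $t$, and then $H$ is a union of disjoint paths. A free step lies in $S$ with probability $m_S/d$, so by Markov's inequality \eqref{eq:good} fails with probability at most $Td^{-1/2}$. Hence $H$ is good with probability tending to one.

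On the event that $H$ is good, the law of $\omega\cup H$ has density
$$\Lambda(\omega)=E_H\big[1(H\text{ good})\,p^{-|H|}\,1(H\subseteq\omega)\big]$$
with respect to $P_p$. We have $E_p\Lambda\to1$, and if $H'$ is an independent copy of $H$,
$$E_p\Lambda^2=E\big[1(H,H'\text{ good})\,p^{-|H\cap H'|}\big].$$
It suffices to show that $E_H\,p^{-|H\cap H'|}\le1+o(1)$ uniformly over good $H'$, since then $\Lambda\to1$ in $L_2$.

Fix a good $H'$, and let $V'$ be the set of tails of its arcs, so that $|V'|\le T$. Let $W_t=p^{-r}$, where $r$ is the number of free steps and arc steps up to time $t$ that traverse an arc of $H'$. Define
$$\nu_t(z)=E[(W_t-1)1(z_t=z)],\qquad N_t=\sum_z\nu_t(z),\qquad M_t=\max_z\nu_t(z).$$
Then $N_0=0$, the sequence $N_t$ is nondecreasing, and we must show that $N_T\to0$. Since $z_t$ is uniform, $E[W_t1(z_t=z)]=\nu_t(z)+1/n$.

If step $t+1$ is free, then
$$\nu_{t+1}(z)=\frac1d\sum_{u:(u,z)\in E}\nu_t(u)+\frac{p^{-1}-1}{d}\sum_{u:(u,z)\in H'}\Big(\nu_t(u)+\frac1n\Big).$$
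All in-degrees and out-degrees in $H'$ are at most one. With $D_t=N_{t+1}-N_t$, we obtain
\begin{align}
\lambda D_t&\le\nu_t(V')+T/n,\qquad \nu_{t+1}(V')\le TN_t/d+D_t,\label{eq:D}\\
M_{t+1}&\le N_t/d+\lambda^{-1}(M_t+1/n).\label{eq:M}
\end{align}
Consider one of the $k$ stretches of free steps, running from time $t_0$ to time $t_1\ge t_0+\ell$. Summing \eqref{eq:D} over the stretch gives
$$(\lambda-1)(N_{t_1}-N_{t_0})\le N_{t_0}+T^2N_{t_1}/d+T^2/n.$$
Since $T^2/n\le T^2/d\to0$, it follows that $N_{t_1}\le CN_{t_0}+o(1)$. Iterating \eqref{eq:M}, and using $M_{t_0}\le N_{t_1}$ and $\lambda^{-\ell}\le1/d$ for large $n$, we also get
$$M_{t_1}\le C(N_{t_1}/d+1/n).$$

If the next step is a jump, then $N_{t_1+1}=N_{t_1}$. If it is an arc step associated with $S$, then by \eqref{eq:good},
$$N_{t_1+1}-N_{t_1}\le\frac1p\Big(M_{t_1}+\frac1n\Big)\frac{|H'\cap S|}{m_S}\le C\Big(\frac{N_{t_1}}\lambda+\frac1{np}\Big)\Big(\frac k{m_S}+d^{-1/2}\Big)\le CN_{t_1}+o(1).$$
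The last inequality uses $npm_S=p|S|\to\infty$ and $np\ge\lambda>1$. Applying these bounds $k$ times yields $N_T=o(1)$.
\end{proof}

Next we remove the free steps. Let $x,y\in V$ and $\gamma\in\Gamma$ be uniform, independent of each other and of $\omega$. We work with functions of $(\omega,x,y,\gamma)$ and display only the argument $\gamma$. All connections refer to $\omega$. Put
$$a(\gamma)=1(x\not\to y,\ x\to\gamma o),\qquad b(\gamma)=1(\gamma o\to y).$$
To a special step with increment $s$ we associate the operator
$$(Of)(\gamma)=\begin{cases}E_s\,f(\gamma s)&\text{for an arc step},\\ 1(\gamma o\to\gamma so)\,f(\gamma s)&\text{for a jump}.\end{cases}$$
These operators are positive, preserve the class of $[0,1]$-valued functions, and do not increase the expectation of a nonnegative function.

\begin{lemma}\label{L.Compose}
Suppose that $d\to\infty$ and $\liminf pd>1$. For fixed $k$, let $O_1,\dots,O_k$ be the operators of special steps, which may depend on $n$. Then $E[a\cdot O_1\cdots O_kb]\to0$.
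\end{lemma}

\begin{proof}
Let $Q$ be the transition operator of $\ell$ free steps. Fix $j_1,\dots,j_k\ge1$ and consider the walk of Lemma~\ref{L.Plant}. If $x\to z_0$, $z_T\to y$, and $z_{t-1}\to z_t$ at every jump, then $x$ reaches $y$ in $\omega\cup H$. Therefore,
\begin{equation}\label{eq:words}
E[a\cdot Q^{j_1}O_1\cdots Q^{j_k}O_kb]\le E\,R(\omega\cup H)-E\,R(\omega)\to0.
\end{equation}

Fix $\eta\in(0,1)$ and let $J=\lceil1/\eta\rceil$. For $f$ with values in $[0,1]$, set
$$f^*=\min\Big\{1,\ \frac2\eta\sum_{j=1}^JQ^jf\Big\}.$$
We claim that
\begin{equation}\label{eq:recur}
E(f-f^*)_+\le3\eta.
\end{equation}
This is a form of Poincar\'e recurrence. Fix $(\omega,x,y)$ and let $B=\{\gamma:f(\gamma)\ge\eta,\ f^*(\gamma)<1\}$. On $B$ we have $\sum_{j=1}^JQ^j1_B<1/2$. Let $(\xi_i)$ be the Markov chain with transition operator $Q$, started from the uniform distribution, which is stationary. The events
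$$\{\xi_i\in B\text{ and }\xi_{i+1},\dots,\xi_{i+J}\notin B\},\qquad0\le i\le J,$$
are disjoint, and each has probability at least $|B|/(2|\Gamma|)$. Hence $|B|/|\Gamma|\le2\eta$. Since $(f-f^*)_+\le\eta+1_B$, we obtain \eqref{eq:recur}.

Now put $f_k=g_k=b$, and recursively $f_{i-1}=O_if_i$ and $g_{i-1}=(O_ig_i)^*$. Then
$$(f_{i-1}-g_{i-1})_+\le O_i(f_i-g_i)_++\big(O_ig_i-(O_ig_i)^*\big)_+,$$
so \eqref{eq:recur} gives $E(f_0-g_0)_+\le3k\eta$. On the other hand,
$$g_0\le(2/\eta)^k\sum_{1\le j_1,\dots,j_k\le J}Q^{j_1}O_1\cdots Q^{j_k}O_kb,$$
so $E[ag_0]\to0$ by \eqref{eq:words}. Thus $\limsup E[af_0]\le3k\eta$, and $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.Bounded}]
By invariance we may replace $F$ by $\gamma F$. If $x$ reaches $y$ in $\omega\cup\gamma F$ but not in $\omega$, then there are distinct arcs $(u_1,v_1),\dots,(u_r,v_r)$ of $F$ such that, in $\omega$,
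\begin{equation}\label{eq:chain}
x\not\to y,\qquad x\to\gamma u_1,\qquad\gamma v_i\to\gamma u_{i+1}\ \ (1\le i<r),\qquad\gamma v_r\to y.
\end{equation}
The number of such sequences of arcs is bounded, so it is enough to show that \eqref{eq:chain} has probability $o(1)$ for each of them. Passing to a subsequence, we may assume that $np$ either tends to infinity or is bounded.

\medskip
\emph{Case 1: $np\to\infty$.} Every orbit of arcs has at least $n$ elements, so it is heavy. Choose $\sigma_0,\dots,\sigma_{2r-1}\in\Gamma$ mapping $o$ to $u_1,v_1,\dots,u_r,v_r$, respectively, and let $s_i=\sigma_{i-1}^{-1}\sigma_i$. Regard $s_i$ as an arc step for odd $i$ and as a jump for even $i$. Since $\gamma\sigma_0$ is uniform, the probability of \eqref{eq:chain} equals $E[a\cdot O_1\cdots O_{2r-1}b]$. This tends to zero by Lemma~\ref{L.Compose}.

\medskip
\emph{Case 2: $np\le K$.} Now $d\ge n/K$ for large $n$. Let $A=\Out(x)$ if $x\not\to y$, and $A=\varnothing$ otherwise. The probability of \eqref{eq:chain} is at most $E\min\{|A|,|\In(y)|\}/n$, so it suffices to prove that $E[|A|\,|\In(y)|]=o(n^2)$. Suppose instead that this expectation is at least $cn^2$ along a subsequence, and restrict to that subsequence.

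For an invariant set of arcs $S$ and a function $f$ on $V$, let $(\Pi_Sf)(u)$ be the average of $f(v)$ over $(u,v)\in S$. Consider random sets $B=B(\omega,x,y)\supseteq\In(y)$, defined along some further subsequence. Call $B$ \emph{admissible} if $1_B$ is at most a constant times a sum of boundedly many functions
$$\Pi_{S_1}\cdots\Pi_{S_k}1_{\In(y)},$$
with $k\ge0$ bounded and every $S_i$ heavy. The set $\In(y)$ is admissible and is disjoint from $A$. By Lemma~\ref{L.Compose}, every admissible $B$ satisfies
\begin{equation}\label{eq:AB}
E|A\cap B|=o(n).
\end{equation}

Let $\beta$ be the supremum of $\liminf E|B|/n$ over all subsequences and all admissible $B$. Fix $\eta>0$, and choose a subsequence and an admissible $B$ with $\liminf E|B|/n>\beta-\eta$. For $u,v\in V$, define
$$\Delta(u,v)=P(\gamma u\notin B,\ \gamma v\in B).$$
This function is $\Gamma$-invariant and satisfies the triangle inequality. Let $S$ be the invariant set of arcs on which $\Delta>3\eta$.

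We claim that $|S|=O(n)$. Otherwise $S$ is heavy along a further subsequence, because $p\ge1/n$. Along it, $B'=B\cup\{\Pi_S1_B\ge\eta\}$ is admissible, so the choice of $B$ gives $\liminf E|B'\setminus B|/n\le\eta$. The average of $\Delta$ over $S$ is
$$\frac1n\,E\sum_{u\notin B}(\Pi_S1_B)(u)\le\eta+\frac{E|B'\setminus B|}n.$$
This is less than $3\eta$ for infinitely many $n$, contrary to the definition of $S$. The claim follows.

By Assumption~\ref{A}, the digraph $(V,E\setminus S)$ is therefore connected for all large $n$ in our subsequence. Its degree is at least $n/(2K)$, so Lemma~\ref{L.Diameter} gives $\Delta(u,v)\le18K\eta$ for all $u,v$. But by \eqref{eq:AB},
$$\frac1{n^2}\sum_{u,v}\Delta(u,v)=\frac{E[|V\setminus B|\,|B|]}{n^2}\ge\frac{E[|A\setminus B|\,|\In(y)|]}{n^2}\ge c-o(1).$$
This is a contradiction when $\eta<c/(18K)$.
\end{proof}

\subsubsection{Concentration of the largest strongly connected component}

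We use two known results on an increasing event $\mathcal A\subseteq\{0,1\}^E$. Write $g(q)=P_q(\mathcal A)$, and recall Russo's formula $g'(q)=\sum_eP_q(e\text{ is pivotal for }\mathcal A)$.
\begin{itemize}
\item \emph{Talagrand} \cite{Talagrand}: there is a universal $c>0$ such that, for $0<q<1$,
$$g'(q)\ge c\,g(q)(1-g(q))\log\frac1{\max_eP_q(e\text{ is pivotal for }\mathcal A)}.$$
\item \emph{Hatami} \cite[Corollary~2.10]{Hatami}: for all $K,\eta>0$ there is $k=k(K,\eta)$ such that, if $q\le1/2$, $g(q)\ge\eta$ and $qg'(q)\le K$, then $P_q(\omega\cup F\in\mathcal A)\ge1-\eta$ for some $F\subseteq E$ with $|F|\le k$.
\end{itemize}

\begin{prop}\label{P.Concentration}
Suppose that Assumption~\ref{A} holds, and let $q_0<q_1\le1$ be sequences with $\liminf q_0d>1$ and $\liminf q_1/q_0>1$. Then there is a sequence $q\in(q_0,q_1)$ such that $\Var_q(X)\to0$.
\end{prop}

\begin{proof}
Let $g_t(q)=P_q(X\ge t)$. Apply the mean value theorem to $E_qX\in[0,1]$ as a function of $\log q$. This gives $q\in(q_0,q_1)$ and a constant $K$ with
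$$\int_0^1qg_t'(q)\,dt=q\frac d{dq}E_qX\le K.$$
Suppose that $\Var_q(X)$ does not tend to zero. Along a subsequence, $X$ converges in law to a nondegenerate limit. So there are $u$ and $\eta>0$ such that, for large $n$,
$$P_q(X\le u)\ge\eta\qquad\text{and}\qquad P_q(X\ge u+2\eta)\ge\eta.$$
Choose $t\in[u+\eta,u+2\eta]$ with $qg_t'(q)\le K/\eta$, and let $\mathcal A=\{X\ge t\}$. Then $\eta\le P_q(\mathcal A)\le1-\eta$. We may assume that $q$ either is bounded away from zero or tends to zero.

In the first case $g_t'(q)$ is bounded. The event $\mathcal A$ is $\Gamma$-invariant and each orbit of arcs has at least $n$ elements, so each arc is pivotal with probability $O(1/n)$. Talagrand's inequality then forces $g_t'(q)\to\infty$, a contradiction.

In the second case $d\to\infty$. Hatami's theorem provides a bounded set $F$ of arcs with $P_q(X(\omega\cup F)\ge t)\ge1-\eta/2$. Thus $X(\omega\cup F)\ge X(\omega)+\eta$ with probability at least $\eta/2$. On this event, let $U$ be the largest strongly connected component of $\omega\cup F$. At most $|U|\,nX(\omega)$ ordered pairs in $U$ are mutually reachable in $\omega$, so at least $\eta^2n^2$ are not. Hence $R(\omega\cup F)\ge R(\omega)+\eta^2/2$. This contradicts Proposition~\ref{P.Bounded}.
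\end{proof}

\subsubsection{From concentration to uniqueness}

The first implication below adapts the sandcastle argument of \cite{EH}. A large out-component that misses the giant would leave room for an abnormally large giant.

\begin{proof}[Proof of Theorem~\ref{T.Unique}]
\emph{(a) implies (b).} Let $p$ be supercritical. For small $\epsilon>0$, so is $q_0=(1-\epsilon)p$. Theorem~\ref{T.TwoPoint} and Proposition~\ref{P.Concentration} give $\delta>0$ and $q\in(q_0,p)$ such that, for large $n$,
$$\min_{x,y}P_q(x\to y)\ge\delta,\qquad\text{and}\qquad\Var_q(X)\to0.$$
By Harris' inequality, $P_q(u\in\Scc(v))\ge\delta^2$ for all $u,v$. In particular, $\beta:=E_qX\ge\delta^2$.

Fix $\theta\in(0,1)$ and let $\eta=\theta\delta^2/4$. For $U\subseteq V$ with $|U|\ge\theta n$, let $\pi(U)$ be the probability that the restriction of $\omega_q$ to $V\setminus U$ has a strongly connected component of size at least $(\beta-\eta)n$. By averaging, there is a vertex $v$ with
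$$P_q\big(|\Scc(v)\setminus U|\ge(\beta-\eta)n\big)\ge(\beta-\eta)\pi(U)\ge\delta^2\pi(U)/2.$$
Since $E_q|\Scc(v)\cap U|\ge\delta^2|U|$, we also have
$$P_q\big(|\Scc(v)\cap U|\ge2\eta n\big)\ge\delta^2/2.$$
Both events are increasing, so $\delta^4\pi(U)/4\le P_q(X\ge\beta+\eta)$. Hence $\pi(U)\to0$, uniformly in $U$.

Let $\C$ be the largest strongly connected component of $\omega_q$, and write $\Out_p$ and $\In_p$ for components in $\omega_p$. The event $\{\Out_p(x)=U\}$ depends only on the arcs with tail in $U$, so it is independent of the restriction of $\omega_q$ to $V\setminus U$. Therefore, uniformly in $x$,
$$P\big(|\Out_p(x)|\ge\theta n,\ \Out_p(x)\cap\C=\varnothing\big)\le P_q(X<\beta-\eta)+\max_{|U|\ge\theta n}\pi(U)\to0.$$
The same holds for $\In_p(y)$. Since $\theta$ is arbitrary, the expected number of pairs with $x\to y$ in $\omega_p$ and $(x,y)\notin\In_p(\C)\times\Out_p(\C)$ is $o(n^2)$.

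Let $\C^*$ be the strongly connected component of $\omega_p$ that contains $\C$. All the pairs inside any other strongly connected component are among those just counted, so the largest other component has $o(n)$ vertices in probability. With high probability $|\C^*|\ge\delta^2n/2$, and so $\C^*=\C_1$. As $\C$ and $\C^*$ have the same in-component and out-component in $\omega_p$, statement (b) follows.

\medskip
\emph{(b) implies (c).} Every pair in $\C_2\times\C_2$ is stray, so $|\C_2|^2\le Z_n$.

\medskip
\emph{(c) implies (a).} Take a molecular subsequence, with constant $K$ and disconnecting set $S$. The digraph $(V,E\setminus S)$ has at least two components. Each is vertex-transitive and, for large $n$, has degree at least $n/(2K)$.

Let $p=16K/n$, and explore an out-component at parameter $p/2$ inside one of these components. Until $n/(4K)$ vertices have been found, the exploration dominates a branching process with offspring law $\mathrm{Bin}(\lfloor n/(4K)\rfloor,8K/n)$, whose mean tends to $2$. So it finds $n/(4K)$ vertices with probability bounded away from zero, and $p$ is supercritical.

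Apply Theorem~\ref{T.TwoPoint} and Harris' inequality to two of the components. Under $P_p$, each contains a strongly connected set of size at least $cn$ with probability at least $c$, for some constant $c>0$. All the arcs of $S$ are closed with probability at least $(1-p)^{Kn}$, which is also bounded away from zero. These three events are independent, and together they imply $|\C_2|\ge cn$. Thus (c) fails.
\end{proof}

\subsection{Phase transition}

As in \cite{Easo}, we obtain the threshold by combining uniqueness with a mean-field lower bound. The point of the next lemma is that the density in its conclusion does not depend on $\alpha$.

\begin{lemma}\label{L.Uniform}
Suppose that Assumption~\ref{A} holds, and let $\alpha,\epsilon,\eta\in(0,1)$. For all large $n$, every $p\le1$ with $\chi((1-\epsilon)p)\ge\alpha n$ satisfies $P_p(X\ge\epsilon^2-\eta)\ge1-\eta$.
\end{lemma}

\begin{proof}
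It is enough to show that $P_p(X\ge\epsilon^2-\eta)\to1$ along any subsequence and any choice of $p=p_n$ satisfying the hypothesis. Choose $0<\epsilon_1<\epsilon$ with $\epsilon_1^2>\epsilon^2-\eta$, and let $q_0=(1-\epsilon)p/(1-\epsilon_1)$. Then $\chi((1-\epsilon_1)q_0)\ge\alpha n$, so $q_0$ is supercritical. By Theorem~\ref{T.TwoPoint} and Proposition~\ref{P.Concentration}, there is $q\in(q_0,p)$ with $\Var_q(X)\to0$.

Let $K=2/(\alpha(1-\epsilon_1))$ and $h=K/n$. Since $\chi((1-\epsilon_1)q)\ge\alpha n$, inequality \eqref{eq:chi} forces $m_h(q)>\epsilon_1$. Hence, for $0<\theta<\epsilon_1/K$,
$$P_q(|\Out(o)|\ge\theta n)\ge\epsilon_1-K\theta.$$
Reversing the arcs gives the same bound for $\In(o)$. By Harris' inequality, the expected fraction of vertices for which both components have size at least $\theta n$ is at least $(\epsilon_1-K\theta)^2$.

Any such vertex outside $\C_1$ belongs to at least $\theta n$ stray pairs. So there are at most $2Z_n/(\theta n)$ of them outside $\C_1$, which is $o(n)$ in expectation by Theorem~\ref{T.Unique}. Letting $\theta\downarrow0$, we get $\liminf E_qX\ge\epsilon_1^2$. The lemma follows from concentration at $q$ and monotonicity.
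\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Phase}]
Choose integers $j=j(n)<n$ tending to infinity so slowly that the conclusion of Lemma~\ref{L.Uniform} holds for $G_n$ with $\alpha=\eta=1/j$ and with each of $1/j,\dots,(j-1)/j$ in place of $\epsilon$. The function $\chi$ increases continuously from $1$ to $n$, so we may define $p_c$ by
$$\chi(p_c)=n/j.$$

For (b), apply this choice of $j$ with $\lfloor\epsilon j\rfloor/j$, which is at most $\epsilon$ and tends to $\epsilon$.

For (a), suppose that $P_{p_n}(L\ge\alpha n)\ge\alpha$ for some $\alpha>0$ and infinitely many $n$. Since $p_n\le(1-\epsilon/2)^2p_c$, Lemma~\ref{L.Hub} gives $\chi(p_c)\ge cn$ for these $n$. This contradicts $j\to\infty$.
\end{proof}

\end{document}
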